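# Two strands determine the higher genus Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Navarro-Betancourt constructed homomorphisms from the framing-preserving part of Gonzalez's group $\mathrm{GRT}_g$ to the higher genus Kashiwara–Vergne groups. For every $g\ge1$ we prove that they are injective. We characterise the pro-unipotent part of $\mathrm{GRT}_g$ by a single equation in the two-strand braid Lie algebra, and show that this equation implies Drinfeld's pentagon and hexagon. We also determine all positive outer derivations of the two-strand algebra. Finally, except possibly for the one-holed torus, the image has infinite codimension in the Kashiwara–Vergne group.

## 1. Introduction

### Previous results

In genus zero, Alekseev and Torossian embedded $\mathrm{GRT}$ in $\mathrm{KRV}$ [AT]. In higher genus, Navarro-Betancourt [NB] constructed homomorphisms
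$$\mathrm{GRT}_1^{g,f}\longrightarrow\overline{\mathrm{KRV}}^f_{g,n+1}.$$
The source is the subgroup of Gonzalez's $\mathrm{GRT}_g$ [Go] preserving a framing $f$. The target is the group of [AKKN], extended by inner automorphisms. Neither the kernel nor the image is determined in [NB]. Taniguchi [Ta] constructed the corresponding map on associators.

The following related results are known.

* For derivations of braid Lie algebras of surfaces that preserve inertia, forgetting a point is injective [NTU, Ts]. In genus one this gives the faithfulness of Enriquez's $\mathfrak{grt}_{ell}$ [Sc, §1.2].
* On punctured surfaces of positive genus, extension to arbitrarily many points is known from *three* points on. See [Ts] for Lie algebras and [Mo, HM] for pro-$\ell$ and profinite groups.
* Two points suffice on the thrice-punctured sphere [Ih]. The analogue for the punctured torus, $\mathcal D_1^{(2)}=\mathfrak{grt}_{ell}$, is recorded as a conjecture in [Sc, §1.2].
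* Felder [Fe] describes by equations a graph-complex analogue of $\mathfrak{grt}_g$ in which the operad is held fixed. In that setting, for large genus, there is an obstruction beyond the Enomoto–Satoh trace in weight 6 [NW].

### Notation

Let $\mathbb K$ have characteristic zero, and let $g\ge1$ and $n\ge0$. Algebras are graded by weight and completed, and maps are continuous. A derivation is *positive* if it raises weight.

Let $H$ have symplectic basis $x^a,y^a$ ($1\le a\le g$) of weight 1, and put $x=x^1$, $y=y^1$. Let $V=H\oplus\bigoplus_{j=1}^n\mathbb Kz^j$, with $z^j$ of weight 2. We call these basis vectors *letters*. Let $L=L_{g,n}$ be the free Lie algebra on $V$, let $A=UL$, and put
$$\omega=\sum_a[x^a,y^a]+\sum_jz^j.$$
A positive derivation $u$ of $L$ is *special* if $u(\omega)=0$ and $u(z^j)\in[z^j,L]$ for all $j$.

For a finite set $I$, the braid Lie algebra $\mathfrak b(I)$ of the once-punctured surface has generators $v_i$ (linear in $v\in H$) and $t_{ij}=t_{ji}$. For distinct indices its relations are
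$$[t_{ij},t_{kl}]=[t_{ij},t_{ik}+t_{jk}]=[v_k,t_{ij}]=[v_i+v_j,t_{ij}]=0,\qquad [v_i,w_j]=\langle v,w\rangle t_{ij}.$$
We label the puncture by $0$ and put $t_{0i}=-\sum_a[x_i^a,y_i^a]-\sum_{j\in I\setminus i}t_{ij}$.

Let $P=\{p_1,\dots,p_n\}$. Then $L=\ker(\mathfrak b(P\cup\{*\})\to\mathfrak b(P))$, with $z^j=t_{p_j*}$, so $\mathfrak b(P)$ acts on $L$. The *two-strand algebra* is
$$\mathfrak h=\mathfrak h_{g,n}=\ker\big(\mathfrak b(P\cup\{1,2\})\to\mathfrak b(P)\big).$$
Put $t=t_{12}$ and $z^j_i=t_{p_ji}$. For $\ell\in L$, define $\ell_1,\ell_2,\ell_{12}\in\mathfrak h$ by substituting $\xi_1$, $\xi_2$, $\xi_1+\xi_2$ for each letter $\xi$. Let $\mathfrak c$ be the ideal generated by $t$, so that $\mathfrak h/\mathfrak c=L\oplus L$. Write $\mathfrak c=\mathfrak c^1\supset\mathfrak c^2\supset\cdots$ for its lower central series.

Let $\mathfrak f'$ be the space of Lie series in two variables without linear term. For $\psi\in\mathfrak f'$ put $\psi^{J,K,M}=\psi(t_{JK},t_{KM})$, where $t_{JK}=\sum_{j\in J,k\in K}t_{jk}$. Drinfeld's Lie algebra $\mathfrak{grt}\subset\mathfrak f'$ [Dr] is defined by
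$$\psi^{1,2,3}+\psi^{3,2,1}=0,\qquad \psi^{1,2,3}+\psi^{2,3,1}+\psi^{3,1,2}=0,$$
$$\psi^{0,1,2}+\psi^{0,12,3}+\psi^{1,2,3}=\psi^{01,2,3}+\psi^{0,1,23}.$$

We have $\mathrm{GRT}_g=\mathrm{GSp}(H)\ltimes\exp\mathfrak{grt}_g^+$. Its action on $L$ is recalled in §2.3.

### New results

**Theorem A.** The action of $\mathrm{GRT}_g$ on $L$ is faithful. In particular, the homomorphisms of [NB] are injective for all $g\ge1$, all $n\geq0$ and all framings.

**Theorem B.** For a special derivation $u$ of $L$, the following are equivalent.

1. $u$ is the sum of the actions of an element of $\mathfrak{grt}_g^+$ and an element of $\mathfrak b(P)$.
2. $u\oplus u$ lifts to a positive derivation of $\mathfrak h$.
3. There are $\psi\in\mathfrak f'$ and $c\in V^*$ such that, for all $\xi\in V$,
$$u(\xi)_{12}-u(\xi)_1-u(\xi)_2=[\psi^{0,2,1},\xi_1]+[\psi^{0,1,2},\xi_2]+c(\xi)\,t.\tag{$\star$}$$

The pair $(\psi,c)$ is unique, and $\psi$ automatically lies in $\mathfrak{grt}$. These derivations form a Lie algebra $\mathfrak w\cong\mathfrak{grt}_g^+\ltimes\mathfrak b(P)$.

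For $n=0$, equation $(\star)$ therefore describes the image of $\mathfrak{grt}_g^+$ exactly. Its framing-preserving part is given by $c=0$.

**Theorem C.** There is an isomorphism
$$\mathrm{Der}^+(\mathfrak h)/\mathrm{ad}\,\mathfrak h\;\cong\;\big(\mathfrak{grt}_g^+\ltimes\mathfrak b(P)\big)/\mathbb K\,\mathrm{ad}\,\omega,$$
where $\mathrm{Der}^+$ denotes all positive derivations. For $g\ge2$,
$$\mathrm{Out}(\mathfrak h_{g,0})\cong S_2\times\big(\mathrm{GRT}_g/\exp(\mathbb K\,\mathrm{ad}\,\omega)\big).$$

**Theorem D.** Let $(g,n)\ne(1,0)$ and $k\ge2$. There is an infinite-dimensional space of special derivations which

* satisfy $(\star)$ modulo $\mathfrak c^k$, with $\psi=0$ and $c=0$;
* lie in the Kashiwara–Vergne Lie algebra for every framing;
* lie outside $\mathfrak w+\mathrm{ad}\,L$, apart from $0$.

In particular, the image of the homomorphism of [NB] has infinite codimension, even after adding braids and inner automorphisms.

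Theorem A is the counterpart for Gonzalez's group of the injectivity theorems above. The main advance is in Theorems B and C. They lower the extension threshold from three points to two, and assume neither symmetry nor preservation of inertia for the lift. For $(g,n)=(1,0)$ they prove, in positive degrees, the conjecture recorded in [Sc].

The construction of [NB] uses only $\mathfrak h/\mathfrak c^2$. Theorem D shows that no truncation of $(\star)$ modulo $\mathfrak c^k$ characterises $\mathfrak w$. We do not decide whether $\mathfrak w$ is the whole Kashiwara–Vergne algebra when $(g,n)=(1,0)$.

## 2. Preliminaries

### 2.1 Braid algebras

The framed algebra $\mathfrak t_g^f(I)$ is obtained from $\mathfrak b(I)$ by adjoining central elements $t_{ii}$ and imposing
$$\sum_a[x_i^a,y_i^a]+\sum_{j\in I\setminus i}t_{ij}=(g-1)t_{ii}.\tag{1}$$
This is Gonzalez's algebra with the corrected normalisation of [Ta]. Let $\mathfrak t_g(I)$ be its quotient by the $t_{ii}$. Let $\mathfrak t(I)$ and $\mathfrak t^f(I)$ be the Drinfeld–Kohno algebras without and with the $t_{ii}$.

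The operadic composition
$$\circ_k:\mathfrak t_g^f(I)\oplus\mathfrak t^f(J)\to\mathfrak t_g^f((I\setminus k)\sqcup J)$$
is a Lie morphism. On the second summand it is the natural map. On the first it is *cabling*: each occurrence of the index $k$ is replaced by a sum over $J$. Thus $J=\emptyset$ deletes a strand, and doubling sends $t_{kk}$ to $t_{11}+t_{22}+2t_{12}$.

We use the standard freeness theorem ([Be, NTU]; see [NB, §4.2]).

> If $0\notin I$ and $i\in I$, the kernel of deleting $i$ from $\mathfrak t_g(I\cup\{0\})$ is free on $H_i$ and the $t_{ij}$, $j\in I\setminus i$. The kernel of deleting $i$ from $\mathfrak t(I)$ is free on the $t_{ij}$.

The subalgebra of $\mathfrak b(I)$ generated by $H_i$ and the $t_{ij}$ is an ideal, with quotient $\mathfrak b(I\setminus i)$. Induction therefore identifies $\mathfrak b(I)$ with $\ker(\mathfrak t_g(I\cup\{0\})\to\mathfrak t_g(\{0\}))$, consistently with our notation $t_{0i}$. The natural map $\mathfrak b(I)\to\mathfrak t_g^f(I\cup\{0\})$ is then also injective. It changes $t_{0i}$ only by a central element, so it preserves the expressions $\psi^{J,K,M}$.

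For $m\in\mathfrak h$, write $m^{J,K}$ for the element of a larger $\mathfrak b(I)$ obtained by cabling strand 1 to $J$ and strand 2 to $K$. Let $R$ consist of $0$ and the strands outside $P\cup J\cup K$. Then
$$t_{01}\mapsto t_{RJ}+(2-2g)\sum_{j<j'\in J}t_{jj'}.$$
The last sum commutes with $t_{RJ}$ and $t_{JK}$. Hence $\psi^{0,1,2}\mapsto\psi^{R,J,K}$, and likewise $\psi^{0,2,1}\mapsto\psi^{R,K,J}$.

### 2.2 The two-strand algebra

The kernel $F_i\subset\mathfrak h$ of deleting strand $i$ is free on $V_i$ and $t$. We have $\mathfrak c=F_1\cap F_2$ and $\mathfrak h=F_1\rtimes L_2=F_1\rtimes L_{12}$. Moreover
$$t_{01}=-\omega_1-t,\quad t_{02}=-\omega_2-t,\quad [t_{01},L_2]=[t_{02},L_1]=[t,L_{12}]=0.\tag{2}$$
In particular, the centraliser of $t$ is $L_{12}\oplus\mathbb Kt$. The element
$$\zeta=t_{01}+t_{02}+t=t_{02}-\omega_1$$
commutes with $t_{01}$, $t_{02}$ and $t$.

By Lazard elimination in $F_1$, the ideal $\mathfrak c$ is free on a copy of $A$, where $a\in A$ corresponds to the adjoint action of $a_1$ on $t$. Thus
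$$M_k:=\mathfrak c^k/\mathfrak c^{k+1}=\mathrm{Lie}_k(A)\subset A^{\otimes k}.$$
A bar denotes the class in $M_k$. Let $\ell\in L$ multiply $A^{\otimes k}$, on either side, through $\sum_i1\otimes\cdots\otimes\ell\otimes\cdots\otimes1$. The actions of $L_1$ and $L_2$ on $M_1$ commute, and $[\xi_2,t]=-[\xi_1,t]$. Hence, for $m\in\mathfrak c^k$,
$$\overline{[\ell_1,m]}=\ell\,\bar m,\qquad\overline{[\ell_2,m]}=-\bar m\,\ell.\tag{3}$$

**Lemma 1.** Let $m\in M_k$.

(a) If $\omega m=0$, then $m=0$.

(b) If $mx\in\omega M_k$, then $m\in\omega M_k$.

(c) If $\omega m=m\omega$, then $m\in\mathrm{Lie}_k(\mathbb K[[\omega]])$.

*Proof.* We may work with homogeneous elements. The Dynkin projection $A^{\otimes k}\to M_k$ commutes with both actions of $L$, so we may also work in $A^{\otimes k}$. This algebra is a domain, which gives (a).

Order words by weight and then lexicographically, with $x$ the largest letter. The leading word of $\omega$ is $xy$. Let $N$ be the span of the words not beginning with $xy$. Division with respect to the first tensor factor gives
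$$A^{\otimes k}=\omega A^{\otimes k}\oplus\big(N\otimes A^{\otimes(k-1)}\big).$$
Right multiplication by $x$ is injective and preserves both summands. This proves (b).

Every nonzero homogeneous class in $A/\mathbb K[[\omega]]$ has a representative $a$ whose leading word $w$ is not a power of $xy$. Then $xyw\ne wxy$. The larger of these two words leads $[\omega,a]$, and it is not a power of $xy$. So $\mathrm{ad}\,\omega$ is injective on $A/\mathbb K[[\omega]]$.

Considering the top weight in the first factor, we see that the diagonal action of $\mathrm{ad}\,\omega$ is injective on $(A/\mathbb K[[\omega]])\otimes A^{\otimes(k-1)}$. The same holds for each other factor, which proves (c). ∎

**Lemma 2.** If $m\in\mathfrak c^2$ and $m^{1,23}=m^{1,2}+m^{1,3}$, then $m=0$.

*Proof.* In $F_1$ write $m=\sum_{k\ge2}f_k(V_1,t)$, with $f_k$ of degree $k$ in $t$. The hypothesis is an identity in the free Lie algebra on $V_1,t_{12},t_{13}$. Setting $t_{13}=t_{12}$ gives $2^kf_k=2f_k$. ∎

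By (3), the class of $[\ell_1,\ell'_2]$ in $M_1=A$ is $\rho(\ell,\ell')$, where $\rho$ is the Fox pairing defined by $\rho(a\xi,\eta b)=a\rho(\xi,\eta)b$ and
$$\rho(v,w)=\langle v,w\rangle,\qquad\rho(z^j,z^j)=-z^j.$$
It vanishes on the other pairs of letters, and when an argument is a scalar. This is the pairing $\rho_G$ of [NB]. It is known ([MT, AKKN]; see [NB, §5.2]) that special derivations preserve it:
$$u\rho(a,b)=\rho(ua,b)+\rho(a,ub).\tag{4}$$

### 2.3 The group $\mathrm{GRT}_g$

By definition, $\mathrm{GRT}_g$ is the group of object-fixing automorphisms of the pointed pair $(\mathbf{PaCD}^f,\mathbf{PaCD}_g^f)$. The objects in arity $I$ are the parenthesised permutations $\alpha,\beta,\dots$ of $I$. The morphisms $\beta\to\alpha$ are the elements $a\,1_{\alpha\beta}$, with $a$ in $U\mathfrak t^f(I)$ or $U\mathfrak t_g^f(I)$ respectively.

The automorphism group of the operad alone is $\mathbb K^\times\ltimes\exp\mathfrak{grt}$, where $\lambda\in\mathbb K^\times$ rescales the $t_{ij}$ ([Dr, BN]; [Go, §2] for the framed version). The derivation attached to $\psi\in\mathfrak{grt}$ acts at $\alpha$ by a derivation $E_\alpha$ of $\mathfrak t^f(I)$. It sends $1_{\alpha\beta}$ to $\psi_{\alpha\beta}1_{\alpha\beta}$, with $\psi_{\alpha\beta}\in\mathfrak t(I)$. These data vanish in arity at most 2, respect relabelling and composition, and satisfy
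$$\psi_{\alpha\beta}+\psi_{\beta\gamma}=\psi_{\alpha\gamma},\qquad E_\alpha-E_\beta=\mathrm{ad}\,\psi_{\alpha\beta},\qquad\psi_{0(12),(01)2}=\psi^{0,1,2}.$$

An element $G\in\mathrm{GRT}_g$ gives automorphisms $G_\alpha$ of $\mathfrak t_g^f(I)$ that respect deletions and rescale the $t_{ii}$. So each object $\alpha$ of arity $\{0,*\}\cup P$ defines an action on $L$. The map of [NB] uses $\alpha=0(p_1(\cdots(p_n*)))$. We prove Theorem A for every $\alpha$. In Theorem B we use $\alpha=\pi(0*)$, with $\pi$ a fixed parenthesisation of $P$.

On $L_{g,0}$ we have $G(\omega)=\lambda\omega$, so the linear part of $G$ lies in $\mathrm{GSp}(H)$ and has multiplier $\lambda$. Conversely, $\mathrm{GSp}(H)$ acts on the pair in the evident way. If the linear part is trivial, then $\lambda=1$, and cabling and conjugation show that each $G_\alpha-\mathrm{id}$ raises weight. We can then take logarithms. This gives $\mathrm{GRT}_g=\mathrm{GSp}(H)\ltimes\exp\mathfrak{grt}_g^+$.

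The morphisms $1_{\alpha\beta}$ of the module come from the operad. An element of $\mathfrak{grt}_g^+$ is therefore a series $\psi\in\mathfrak{grt}$ together with positive derivations $D_\alpha$ of $\mathfrak t_g^f(I)$ that respect relabelling and satisfy
$$D_\alpha-D_\beta=\mathrm{ad}\,\psi_{\alpha\beta},\qquad D_{\alpha\circ_k\gamma}(a\circ_kb)=(D_\alpha a)\circ_k(E_\gamma b).\tag{5}$$

Let $u$ be the induced derivation of $L_{g,0}$. The element $D_{(0*)}v_*$ vanishes when $*$ is deleted, so it equals $u(v)_*-\frac12c(v)t_{**}$ for some $c\in H^*$. The framing section $v\mapsto v_*$ of [NB] is preserved exactly when $c=0$. Now (5) forces
$$D_\alpha t_{ij}=E_\alpha t_{ij},\qquad D_\alpha v_i=u(v)_i-\tfrac12c(v)t_{ii}+[\psi_{\alpha,(\gamma\,i)},v_i],\tag{6}$$
where $\gamma$ is any parenthesisation of $I\setminus i$. Given (6), compatibility on $v_*$ with doubling $*$ in $(0*)$ is exactly $(\star)$ for $n=0$.

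## 3. Equation $(\star)$ implies Drinfeld's relations

**Lemma 3.** In $\mathfrak b(P\cup\{1,\dots,m\})$ put $s_i=t_{im}$ for $0\le i<m$, and let $\xi$ be a letter. Then $s_0,\dots,s_{m-1},\xi_m$ freely generate an associative subalgebra of the enveloping algebra.

Suppose that Lie series $Q_1,\dots,Q_m$ in the $s_i$ satisfy $\sum_{i=1}^m[Q_i,\xi_i]=0$, and put $Q_0=0$. Then every word containing $s_j$ has the same coefficient in $Q_m$ as in $Q_j$.

*Proof.* The elements $V_m,s_1,\dots,s_{m-1}$ are free, and $s_0=-\omega_m-\sum_{i\ge1}s_i$. The leading words of $\omega_m,\xi_m,s_1,\dots,s_{m-1}$ are $xy,\xi,s_1,\dots,s_{m-1}$. These freely generate a monoid, which proves the first assertion.

The hypothesis reads $[Q_m,\xi_m]=\sum_{1\le i<m}[\xi_i,Q_i]$. The derivation $\mathrm{ad}\,\xi_i$ sends $s_i$ to $s_i\xi_m-\xi_ms_i$ and kills the other $s_j$.

Let $a_i$ be the coefficient of $s_{j_1}\cdots s_{j_r}$ in $Q_i$. Insert $\xi_m$ after the $k$-th letter of this word and compare coefficients. For $0<k<r$ we get $0=a_{j_k}-a_{j_{k+1}}$. For $k=r$ we get $a_m=a_{j_r}$. ∎

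**Proposition 4.** Suppose that $(\star)$ holds for one letter $\xi$. Then $u(\xi)$ determines $\psi$ and $c(\xi)$, and $\psi\in\mathfrak{grt}$.

*Proof.* For uniqueness, suppose $u(\xi)=0$. The weight-two part gives $c(\xi)=0$. Apply Lemma 3 with $m=2$ to
$$Q_1=\psi^{0,2,1}=\psi(s_0,s_1),\qquad Q_2=\psi^{0,1,2}=\psi(-s_0-s_1,s_1).$$
Every word of $Q_2$ contains $s_0$. So $Q_2=0$ and $\psi=0$.

In general, let $R$ be the right side of $(\star)$ without the term $c(\xi)t$. Then $R=\ell_{12}-\ell_1-\ell_2-c(\xi)t$ with $\ell=u(\xi)$. Consequently
$$R^{1,2}+R^{12,3}-R^{2,3}-R^{1,23}=0.$$
Expand this identity and add $[\psi^{0,1,2},\xi_3]=0$. The result is $\sum_{i=1}^3[Q_i,\xi_i]=0$, where
$$\begin{aligned}
Q_1&=\psi^{03,2,1}+\psi^{0,3,12}-\psi^{0,23,1},\\
Q_2&=\psi^{03,1,2}+\psi^{0,3,12}-\psi^{01,3,2}-\psi^{0,1,23},\\
Q_3&=\psi^{0,1,2}+\psi^{0,12,3}-\psi^{01,2,3}-\psi^{0,1,23}.
\end{aligned}$$
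Regard these as elements of $\mathfrak t(\{0,1,2,3\})$. Each vanishes when strand 3 is deleted, so each is a Lie series in $s_0,s_1,s_2$, and Lemma 3 applies.

Setting $s_0=0$ amounts to deleting strand 0. This sends $Q_1,Q_2,Q_3$ to
$$\psi^{3,2,1},\qquad\psi^{3,1,2}-\psi^{1,3,2},\qquad-\psi^{1,2,3}.$$
By the lemma, $Q_3$ does not involve $s_0$. Thus $Q_3=-\psi^{1,2,3}$, which is the pentagon.

The three series just displayed have no linear terms, so all their words contain both $s_1$ and $s_2$. By the lemma they are equal. This gives the other two relations. ∎

**Proof of Theorem A.** Deleting $P$ maps $L$ equivariantly onto $L_{g,0}$, and the two objects of arity $\{0,*\}$ give the same action. So we may assume $n=0$. An element acting trivially on $L$ lies in $\exp\mathfrak{grt}_g^+$, and its logarithm has $u=0$. Proposition 4 gives $\psi=0$ and $c=0$. By (6), every $D_\alpha$ vanishes. ∎

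## 4. Derivations of the two-strand algebra

**Lemma 5.** Let $D$ be a positive derivation of $\mathfrak h$.

(a) $D$ preserves $F_1$ and $F_2$, so it induces a derivation $u\oplus u'$ of $L\oplus L$.

(b) $u(\omega)\in[\omega,L]$ and $u(z^j)\in[z^j,L]$.

(c) If $u(\omega)=0$, there is $\phi\in\mathfrak c$ such that
$$Dt_{01}=[\phi,t_{01}],\qquad D\ell_2=u'(\ell)_2+[\phi,\ell_2]\quad(\ell\in L).$$
If also $D\zeta=0$, then $\phi=\lambda t+\psi^{0,1,2}$ with $\lambda\in\mathbb K$ and $\psi\in\mathfrak f'$.

The same statements hold with the strands exchanged.

*Proof.* (a) Let $\theta:\mathfrak h\to L$ be $D$ followed by deletion of strand 2. For $0\neq w\in H$, the relation $[w_1,w_2]=0$ gives $[w,\theta w_2]=0$. Since $\theta w_2$ has weight at least 2, it vanishes. Then $t=[x_1,y_2]$ gives $\theta t=0$, and $[x_1,z_2^j]=0$ gives $\theta z_2^j=0$. So $D$ preserves $F_2$, and by symmetry $F_1$.

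(b) Write $Dt_{01}=-u(\omega)_1+e$ and $D\omega_2=u'(\omega)_2+f$, with $e,f\in\mathfrak c$. By (2), $[\ell_1,\omega_2]=-[\ell_1,t]$. Applying $D$ to $[t_{01},\omega_2]=0$ therefore gives, in $M_1$,
$$u(\omega)+\bar e\,\omega-\omega\bar f=0.$$
Hence $u(\omega)\in A\omega+[\omega,A]$.

Choose a graded complement $C$ of $\mathbb K\omega$ in $L$. It contains all weights at least 3, so it contains $u(\omega)$ and is stable under $\mathrm{ad}\,\omega$. By Poincaré–Birkhoff–Witt, $A=\mathrm{sym}(SC)\oplus A\omega$. The resulting projection $A\to S^1C=C$ kills $A\omega$ and commutes with $\mathrm{ad}\,\omega$. Thus $u(\omega)\in[\omega,C]$.

By §2.1, $\mathfrak h$ is the kernel of deleting 1 and 2 from $\mathfrak t_g(\{0,1,2\}\cup P)$, and similarly for $L$. So the transposition $(0\,p_j)$ acts compatibly on both. It exchanges $-\omega$ and $z^j$. Conjugating $D$ by it proves the assertion about $z^j$.

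(c) Put $e=Dt_{01}\in\mathfrak c$ and $f(\ell)=D\ell_2-u'(\ell)_2\in\mathfrak c$. By (2),
$$[e,\ell_2]+[t_{01},f(\ell)]=0.$$
Suppose $e\in\mathfrak c^k$. Lemma 1(a) gives $f(\ell)\in\mathfrak c^k$, and then $\bar e\,x=\omega\overline{f(x)}$ in $M_k$. By Lemma 1(b), $\bar e=\omega\bar\phi_k$ for some $\phi_k\in\mathfrak c^k$. Replacing $D$ by $D-\mathrm{ad}\,\phi_k$ moves $e$ into $\mathfrak c^{k+1}$.

The sum $\phi=\sum_k\phi_k$ converges. For $D-\mathrm{ad}\,\phi$ we have $e=0$, and hence $f=0$. This proves the formulas.

Now suppose that the original $D$ kills $\zeta$. Applying it to $[\zeta,t_{01}]=0$ gives $[[\zeta,\phi],t_{01}]=0$. So $[\zeta,\phi]=0$ by Lemma 1(a). On $M_k$, $\mathrm{ad}\,\zeta$ acts by $m\mapsto m\omega-\omega m$. By Lemma 1(c), the leading term of $\phi$ is that of a Lie series in the elements $(\mathrm{ad}\,t_{01})^jt$, $j\ge0$. Such a series commutes with $\zeta$, so we may subtract it and repeat. Thus $\phi$ is itself such a series, which is the stated form. ∎

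**Proposition 6.** After adding an inner derivation, every positive derivation $D$ of $\mathfrak h$ has the form
$$Dt=0,\quad D\ell_1=u(\ell)_1+[\psi^{0,2,1},\ell_1],\quad D\ell_2=u(\ell)_2+[\psi^{0,1,2},\ell_2],\tag{7}$$
where $u$ is special and $(u,\psi)$ satisfies $(\star)$ for some $c$. If the original $u'$ kills $\omega$, we can take $u=u'$.

*Proof.* By Lemma 5(b), adding a derivation in $\mathrm{ad}(L_1+L_2)$ achieves $u(\omega)=u'(\omega)=0$. We leave $u'$ unchanged if it already kills $\omega$, and no later step changes $u'$.

By Lemma 5(c) with the strands exchanged, we may further arrange $Dt_{02}=D\omega_1=0$. Then $D\zeta=0$. By Lemma 5(c),
$$e:=Dt=-Dt_{01}=[t_{01},\phi]$$
is a Lie series in $\omega_1$ and $t$ without linear term.

*Claim: $e=[t,\chi]$ for a Lie series $\chi$ in $\omega_1$ and $t$.*

Work in $UF_1=\mathbb K\langle\!\langle V,t\rangle\!\rangle$ and drop the subscript 1. The derivation $\partial=\mathrm{ad}\,x_{12}$ satisfies $\partial t=0$ and $\partial\omega=[x,\omega]+[x,t]$. Applying $D$ to $[x_{12},t]=0$ gives
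$$\partial e\in[t,\mathfrak h]=[t,F_1].$$

The series $e$ contains no pure power of $t$. Moving initial letters $t$ to the end of each word, we can write $e=[t,\chi]+e'$. Here $\chi$ and $e'$ are associative series in $\omega$ and $t$, and every word of $e'$ begins with $\omega$. Then $\partial e'\in[t,UF_1]$.

Suppose $e'\neq0$, and let $e''$ be its part of lowest degree in $t$. Then $\partial_0e''\in[t,UF_1]$, where $\partial_0\omega=[x,\omega]$ and $\partial_0t=0$. Consider the linear map on $UF_1$ that moves the initial run of $t$'s in a word to its end. It kills $[t,UF_1]$. It fixes $\partial_0e''$, none of whose words begins with $t$. Hence $\partial_0e''=0$.

But $\omega,x,t$ are free variables by Lemma 3. In these variables, the part of $\partial_0e''$ beginning with $x$ is $xe''\ne0$. This contradiction shows $e=[t,\chi]$. The Poincaré–Birkhoff–Witt projection onto Lie series commutes with $\mathrm{ad}\,t$, so we may take $\chi$ to be a Lie series. This proves the claim.

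Add $\mathrm{ad}\,\chi$ to $D$. Now $Dt=0$, and still $D\zeta=0$ and $u(\omega)=0$. Since $D$ preserves the centraliser of $t$, we obtain $u=u'$ and
$$D\xi_{12}=u(\xi)_{12}-c(\xi)t$$
for some $c\in V^*$. The derivation $u$ is special by Lemma 5(b).

Apply Lemma 5(c) to both strands. It gives $\phi=\lambda t+\psi^{0,1,2}$ and $\tilde\phi=\tilde\lambda t+\tilde\psi^{0,2,1}$ with
$$[\tilde\phi,\xi_1]+[\phi,\xi_2]=u(\xi)_{12}-u(\xi)_1-u(\xi)_2-c(\xi)t.$$
The right side is symmetric in the strands. With $\mu=\lambda-\tilde\lambda$ and $\delta=\psi-\tilde\psi$, it follows that
$$[-\mu t-\delta^{0,2,1},\xi_1]+[\mu t+\delta^{0,1,2},\xi_2]=0.$$
Lemma 3 gives $\delta=0$ and $\mu=-\mu$. Subtracting $\lambda\,\mathrm{ad}\,t$, which kills $\xi_{12}$, yields (7) and $(\star)$. ∎

## 5. Proofs of Theorems B and C

### 5.1 The implications $1\Rightarrow2\Rightarrow3$

An element of $\mathfrak{grt}_g^+$ acts on $L$ by $D_\alpha$, where $\alpha=\pi(0*)$. This kills $t_{0*}=-\omega$. Let $\beta$ be obtained from $(\pi\,0)$ by doubling $p_j$ to $(p_j*)$. Then $D_\alpha z^j=[\psi_{\alpha\beta},z^j]$. Moreover $\psi_{\alpha\beta}\in L$, because $\alpha$ and $\beta$ agree after deleting $*$. So the action is special. The derivation $D_{\pi(0(12))}$ provides a lift to $\mathfrak h$.

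An element $b\in\mathfrak b(P)$ commutes with $t_{0*}$. Doubling $p_j$ to $\{p_j,*\}$ changes $b$ by an element of $L$, and the result commutes with $z^j$. So $\mathrm{ad}\,b$ is special. It lifts to $\mathrm{ad}\,b$ on $\mathfrak h$.

This proves $1\Rightarrow2$. Proposition 6 proves $2\Rightarrow3$.

### 5.2 The implication $3\Rightarrow1$ for $n=0$

**Proposition 7.** For $n=0$, every special solution $u$ of $(\star)$ comes from $\mathfrak{grt}_g^+$.

*Proof.* By Proposition 4, $\psi\in\mathfrak{grt}$. Define $D_\alpha$ on generators by (6). The choice of $\gamma$ is immaterial, because $\mathfrak t(I\setminus i)$ commutes with $v_i$. The first identity in (5) holds on generators, and relabelling is respected.

*Compatibility with composition.* On the generators $t_{ij}$, the second identity in (5) is a property of the $E_\alpha$. On $v_i$ it suffices to check deletion and doubling of a strand $k$. By the first identity we may take $\alpha=(\gamma\,i)$.

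If $k\ne i$, both sides are $u(v)_i-\frac12c(v)t_{ii}$. If $i$ is deleted, both sides vanish. If $i$ is doubled, the identity is $(\star)$ with strand 0 cabled to $I\setminus i$.

*The defining relations.* Evaluate $D_\alpha$ on a relation by the Leibniz rule. The result does not depend on $\alpha$, since changing $\alpha$ adds an inner derivation. So we may choose $\alpha$ separately for each relation.

* The relations among the $t_{ij}$ are preserved by $E_\alpha$. Centrality of $t_{ii}$ is preserved because $E_\alpha t_{ii}=0$.
* For $[v_k,t_{ij}]=0$, take $\alpha=(\gamma\,k)$. Then $D_\alpha v_k$ commutes with $t_{ij}$, and $E_\alpha t_{ij}\in\mathfrak t^f(I\setminus k)$ commutes with $v_k$.
* For $[v_i+v_j,t_{ij}]=0$, take $\alpha$ containing $(ij)$. Then $E_\alpha t_{ij}=0$. Also $D_\alpha(v_i+v_j)$ lies in the image of doubling, which commutes with $t_{ij}$.
* For (1), take $\alpha=(\gamma\,i)$. The first sum is sent to $u(\omega)_i=0$. The second is cabled from arity 2, so $E_\alpha$ kills it.

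It remains to treat $r_{ij}=[v_i,w_j]-\langle v,w\rangle t_{ij}$. By cabling it suffices to take $r_{12}$ and $\alpha=0(12)$. The value of $D_\alpha$ on it is
$$B=\big[u(v)_1+[\psi^{0,2,1},v_1],\,w_2\big]+\big[v_1,\,u(w)_2+[\psi^{0,1,2},w_2]\big]\in\mathfrak c.$$
Doubling strand 2 sends $r_{12}$ to $r_{12}+r_{13}$. Compatibility with cabling and independence of $\alpha$ therefore give
$$B^{1,23}=B^{1,2}+B^{1,3}.$$

Let $b,b'\in\mathbb K[[\omega]]$ be the classes of $\psi^{0,1,2}$ and $\psi^{0,2,1}$ in $M_1$. We have
$$0=E_{0(12)}(t_{01}+t_{02})=[\psi^{0,1,2},t_{01}]+[\psi^{0,2,1},t_{02}].$$
By (3) this gives $\omega b=b'\omega$, so $b=b'$. By (3) and (4), the class of $B$ in $M_1$ is
$$\rho(uv,w)+\rho(v,uw)+v(b-b')w=0.$$
Thus $B\in\mathfrak c^2$, and Lemma 2 gives $B=0$.

The $D_\alpha$ are therefore derivations. They satisfy (5) on generators, hence everywhere. ∎

### 5.3 Adding punctures

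Let $\mathfrak w_n$ be the space of special solutions of $(\star)$ on $L_{g,n}$. For $n\geq1$, setting $z^n=0$ defines a map $\mathfrak w_n\to\mathfrak w_{n-1}$.

**Proposition 8.** The adjoint action maps $K=\ker(\mathfrak b(P)\to\mathfrak b(P\setminus p_n))$ bijectively onto the kernel of $\mathfrak w_n\to\mathfrak w_{n-1}$.

*Proof.* By §5.1, $K$ maps into this kernel. Let $u$ be any element of the kernel. Set $z^n=0$ in $(\star)$ and apply Proposition 4. This gives $\psi=0$ and $c|_H=0$, while $c(z^j)=0$ by weight. Hence
$$u(\xi)_{12}=u(\xi)_1+u(\xi)_2\qquad(\xi\in V).\tag{8}$$

Now rename $p_n$ as 1 and $*$ as 2. Use the notation of §2.2 for $\mathfrak h_{g,n-1}$, and put $L'=L_{g,n-1}$. Then $L=F_2$, $z^n=t$ and $K=L'_1$. All values of $u$ lie in $\mathfrak c$.

Since $u(t)\in[L,t]$, its class in $M_1=UL'$ lies in $L'$. The class of $[\ell_1,t]$ is $\ell$. So there is a unique $\ell\in L'$ with $(u-\mathrm{ad}\,\ell_1)(t)\in\mathfrak c^2$. It remains to prove that $u(t)\in\mathfrak c^2$ forces $u=0$.

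For $j<n$ write $u(z^j)=[a_j,z^j]$. Modulo $\mathfrak c$, the element $a_j$ commutes with $z^j$, so it is a multiple of $z^j$. We may thus take $a_j\in\mathfrak c$. By (3), the equation $u(\omega)=0$ gives
$$\sum_a\big(\overline{u(x^a)}\,y^a-\overline{u(y^a)}\,x^a\big)+\sum_{j<n}\bar a_j\,z^j=0$$
in $UL'$. Comparing last letters shows that all the barred terms vanish. So $u(\xi)\in\mathfrak c^2$ for every letter $\xi$. After our renaming, (8) is the additivity hypothesis of Lemma 2 for $u(\xi)$. Hence $u=0$. ∎

**Proof of Theorem B.** By induction on $n$, the kernel of $\mathfrak w_n\to\mathfrak w_0$ is $\mathfrak b(P)$, acting faithfully. Theorem A and Proposition 7 identify $\mathfrak w_0$ with $\mathfrak{grt}_g^+$. The action of $\mathfrak{grt}_g^+$ on $L$ splits this map. This proves $3\Rightarrow1$.

Condition 2 is closed under brackets, so $\mathfrak w=\mathfrak w_n$ is the stated semidirect product. The assertions about $(\psi,c)$ are Proposition 4. ∎

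**Proof of Theorem C.** By Propositions 4 and 6, all positive lifts of a given $u\in\mathfrak w$ agree modulo inner derivations. This defines a Lie morphism $\mathfrak w\to\mathrm{Der}^+(\mathfrak h)/\mathrm{ad}\,\mathfrak h$. It is surjective by Proposition 6.

If a lift of $u$ is inner, then $u=\mathrm{ad}\,\ell$ with $[\ell,\omega]=0$, so $\ell\in\mathbb K\omega$. Conversely, $\mathrm{ad}\,\omega$ is special and lifts to $\mathrm{ad}\,\omega_{12}$. This proves the first isomorphism.

Let $n=0$ and $g\ge2$. Then $\mathfrak h$ is generated in weight 1, so $\mathrm{Aut}\,\mathfrak h$ is the semidirect product of the graded automorphisms and $\exp\mathrm{Der}^+(\mathfrak h)$. In weight 1,
$$[a_1+b_2,v_1+w_2]=[a,v]_1+[b,w]_2+\big(\langle a,w\rangle+\langle b,v\rangle\big)t.$$
The weight-one centraliser of a nonzero element $a_1+b_2$ has dimension $2g$ if $a=0$ or $b=0$, and dimension at most 2 otherwise.

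Up to exchanging the strands, a graded automorphism therefore preserves $H_1$ and $H_2$. It then preserves $\mathbb Kt=[H_1,H_2]$ and its weight-one centraliser $H_{12}$. So it acts on both strands by the same element of $\mathrm{GSp}(H)$. Finally, exchanging the strands commutes with $\mathrm{GSp}(H)$ and with the derivations (7). This gives the second isomorphism. ∎

## 6. Comparison with Kashiwara–Vergne

Define $q:A\to A$ by $q(V)=0$ and
$$q(ab)=q(a)b+aq(b)+\rho(a,b).$$
The class of $\ell_{12}-\ell_1-\ell_2$ in $M_1$ is $q(\ell)$. Indeed, both expressions vanish on $V$, and by (3) they obey the same rule on brackets.

A framing $f$ determines a derivation $\partial^f$ of $A$ that sends letters to scalars. Put $q^f=q+\partial^f$. We use two known facts.

* The graded Goldman double bracket and Turaev cobracket are obtained from $\rho$ and $q^f$ by Hopf algebra operations ([MT, Ma]; see [NB, §5.1]).
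* Special automorphisms preserving these operations belong to $\mathrm{KRV}^f_{g,n+1}$ [AKKN, Theorem 8.21].

If $u$ is special, then $[q^f,u]$ is a derivation of $A$, by (4). If also $u(V)\subset[L,L]$, its value on a letter $\xi$ is $q(u(\xi))$, because $\partial^f$ kills $[L,L]$. This gives the following criterion.

> A special derivation with $u(V)\subset[L,L]$ and $q(u(V))=0$ lies in the Kashiwara–Vergne Lie algebra for every framing.

For comparison, reducing $(\star)$ modulo $\mathfrak c^2$ gives $q(u(\xi))=[b,\xi]+c(\xi)$ with $b\in\mathbb K[[\omega]]$. When $c=0$ and $u(V)\subset[L,L]$, this says that $[q^f,u]$ is inner. That is the infinitesimal form of the Kashiwara–Vergne condition in [NB, Appendix B].

**Proof of Theorem D.** By Brown's theorem [Br], $\mathfrak{grt}$ contains a free Lie algebra on homogeneous generators $\sigma_3,\sigma_5,\dots$. The Ihara bracket is additive for the degree in the second variable. Taking iterated brackets, we find nonzero homogeneous elements $\psi\in\mathfrak{grt}$, of infinitely many degrees $d$, all of whose monomials have degree at least $k$ in the second variable.

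Fix such a $\psi$. Enriquez's splitting theorem ([En]; see [Sc, (1.2.1) and Theorem 1.2.1]) gives a derivation $u^\circ$ of $L_{1,0}$, killing $[x,y]$, such that
$$v_1\mapsto u^\circ(v)_1+[\psi^{0,2,1},v_1],\quad v_2\mapsto u^\circ(v)_2+[\psi^{0,1,2},v_2],\quad v_0\mapsto u^\circ(v)_0$$
defines a derivation of $\mathfrak h_{1,0}$. Here $v_0=-v_1-v_2$, and $\mathfrak h_{1,0}$ is Enriquez's $\mathfrak t_{1,3}$ with its third strand labelled 0.

Keep only the component that raises weight by $2d$. Then $u^\circ(v)$ has odd weight, so $u^\circ(v)_0=-u^\circ(v)_{12}$. Hence $(u^\circ,\psi)$ satisfies $(\star)$ with $c=0$. By the choice of $\psi$, the right side lies in $\mathfrak c^k$.

Extend $u^\circ$ to a derivation $u$ of $L_{g,n}$ by sending every other letter to zero. It is special, and $u(V)\subset[L,L]$. The natural map $\mathfrak h_{1,0}\to\mathfrak h_{g,n}$ fixes $t$. It is injective, since it is injective on both factors of $F_1\rtimes L_2$. Thus
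$$u(\xi)_{12}-u(\xi)_1-u(\xi)_2\in\mathfrak c^k$$
for all $\xi$. Since $k\ge2$, the criterion above puts $u$ in every Kashiwara–Vergne algebra of this surface.

Suppose $u\in\mathfrak w$, with data $(\psi',c')$. Since $(g,n)\ne(1,0)$, the derivation $u$ kills a letter. Proposition 4 gives $\psi'=0$, and $c'=0$ by weight. So $u^\circ(x)_{12}=u^\circ(x)_1+u^\circ(x)_2$ in $\mathfrak h_{1,0}$. Proposition 4 now gives $\psi=0$, a contradiction.

The space $\mathfrak w$ is graded, so the span of these derivations, one for each degree $d$, meets $\mathfrak w$ trivially. It also meets $\mathfrak w+\mathrm{ad}\,L$ trivially, because special inner derivations lie in $\mathbb K\,\mathrm{ad}\,\omega\subset\mathfrak w$.

Finally, changing the parenthesisation changes the action of $\mathfrak{grt}_g^+$ by $\mathrm{ad}\,\psi_{\alpha\beta}$, with $\psi_{\alpha\beta}\in\mathfrak b(P)+L$. So the action used in [NB] takes values in $\mathfrak w+\mathrm{ad}\,L$. The last assertion of the theorem follows. ∎
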